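\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\dket}[1]{\|#1\rangle\!\rangle}
\newcommand{\dbra}[1]{\langle\!\langle#1\|}

\begin{document}
\title[Quantum rate-distortion theory is dual to the quantum capacity]{Quantum rate-distortion theory is dual\\ to the quantum capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the lossy compression of quantum sources is dual to the transmission of quantum information through noisy channels.
Our main result is a formula for the unassisted quantum rate-distortion function of any finite-dimensional memoryless source: it equals the entropy of the source minus the largest entropy per copy that a quantum transport plan with the given cost can remove from a state whose average one-copy marginal is the source.
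The subtracted term is a regularized coherent information, and we show that rate-distortion functions and quantum capacities determine each other.
It follows that the rate-distortion function has no additive single-letter formula: two independent incompressible sources can be compressible together, and no fixed block length suffices to detect compressibility.
We also prove an exponential strong converse and a quantum Shannon lower bound.
The bound determines the rate-distortion function of the isotropic qubit source within $0.07$ qubits.
It also implies that the entropy difference between two states of a bosonic system is at most their squared quantum Wasserstein distance, with optimal constant.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Rate-distortion theory \cite{shannon,csiszar} determines how much a source of information can be compressed when an imperfect reconstruction is tolerated.
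For classical memoryless sources with finite alphabet the theory is complete:
\begin{itemize}
\item the optimal rate is given by an optimization over a single copy of the source;
\item independent sources can be compressed separately at no loss;
\item below the optimal rate, the probability of meeting the distortion constraint decays exponentially with the number of copies.
\end{itemize}

The problem has a natural formulation in terms of optimal transport.
Let $X$ be the source, and let $c(y,x)$ be the cost of reconstructing the letter $x$ as $y$.
The least rate compatible with the average cost $D$ is
\begin{equation}\label{eq:classical}
R(D)=\min I(X;Y)=H(X)-\max H(X|Y)\,,
\end{equation}
where both optimizations run over the couplings between $X$ and an arbitrary $Y$ with $\mathbb{E}\,c(Y,X)\le D$.
The last term counts the source strings with the right statistics that lie within distortion $D$ of a single reconstruction string.
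It is therefore the entropy per letter that is removed by transporting such a ball onto its center.
Shannon already observed that \eqref{eq:classical} is a covering counterpart of the packing problem that defines the capacity of a channel \cite{shannon}.

\subsection{Our contribution}
The quantum version of the problem asks for the least number of qubits per copy needed to store a quantum source with a given distortion.
It was posed by Barnum \cite{barnum}, and studied for the isotropic qubit source by Devetak and Berger \cite{devetakberger}.
Datta, Hsieh and Wilde \cite{dhw} proved a single-letter formula for the case where entanglement is free.
For the unassisted problem, they obtained a regularized formula in terms of the entanglement of purification \cite{thld}.
Wilde, Datta, Hsieh and Winter \cite{wdhw} extended these results to arbitrary distortion observables, and singled out the existence of a single-letter formula for the unassisted rate as an important open problem.
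The entanglement of purification has recently been proved to be non-additive \cite{krohn,khanian}.
This does not settle the problem, since the formula of \cite{dhw} also contains a minimization over channels.
De Palma and Trevisan \cite{dpt} introduced a theory of optimal transport whose plans are quantum channels, and proposed quantum rate-distortion coding as its most natural application.

Our main result (Theorem~\ref{thm:main}) carries out this proposal and provides the quantum counterpart of the last expression in \eqref{eq:classical}:
\begin{equation}\label{eq:intro}
R_\rho(D)=S(\rho)-\sup_{n,\,\rho_n,\,\sigma_n}\frac{S(\rho_n)-S(\sigma_n)}{n}\,.
\end{equation}
Here $\rho_n$ is any state of $n$ copies whose average one-copy marginal is the source $\rho$, and $\sigma_n$ is any state onto which $\rho_n$ can be transported with cost at most $nD$.
The state $\rho_n$ need not be $\rho^{\otimes n}$, and no ancillary system appears.

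The entropy difference in \eqref{eq:intro} is the coherent information of a partial trace.
We use this fact to prove that the quantum capacity of every channel can be read off from rate-distortion functions (Theorem~\ref{thm:QtoR}), and that every rate-distortion function is a Legendre transform of limits of quantum capacities (Theorem~\ref{thm:RtoQ}).
The single-letter problem of \cite{wdhw} is therefore the single-letter problem for the quantum capacity.
In particular, no formula that is additive over independent sources exists.
Lossy compression can be superactivated (Corollary~\ref{cor:super}), the regularization in \cite{dhw} cannot be truncated at any fixed block length (Corollary~\ref{cor:unbounded}), and the optimal rate of a single maximally mixed qubit can encode the capacity of the depolarizing channel (Corollary~\ref{cor:depol}).

Formula \eqref{eq:intro} also leads to positive results.
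We prove an exponential strong converse for the excess-distortion criterion of \cite{drrw} (Theorem~\ref{thm:strong}), and a single-letter lower bound that generalizes Shannon's (Theorem~\ref{thm:SLB}).
For the isotropic qubit source, we obtain the optimal rate within $0.07$ qubits at every distortion (Corollary~\ref{cor:iso}).
For quantum Gaussian systems, we obtain a sharp continuity bound for the entropy in terms of the distance of \cite{dpt}, which involves no energy bound (Theorem~\ref{thm:gauss}).

Two earlier works are close in spirit.
Horodecki and Piani \cite{piani} expressed the entanglement of purification of a fixed state as an entropy minus a maximal coherent information, and their identity underlies our Lemma~\ref{lem:env}.
Atif, Sohail and Pradhan \cite{atif} obtained a coherent-information formula, dual to channel coding, for a different task, in which the distortion is replaced by a global constraint on a backward channel.
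The new step here is the achievability of \eqref{eq:intro} for an arbitrary correlated $\rho_n$.
We extract $\rho_n$ from the source with a small probability $p$, and show that what is left is as compressible as the source up to an error of order $p^2$.

The paper is structured as follows.
Section~\ref{sec:def} introduces couplings and codes.
Section~\ref{sec:main} contains the proofs of \eqref{eq:intro} and of the strong converse, and Section~\ref{sec:Q} establishes the connection with the quantum capacity.
Section~\ref{sec:SLB} is devoted to the lower bound and its applications.
We conclude in Section~\ref{sec:concl}.
Appendix~\ref{sec:app} contains an auxiliary lemma.

\section{Quantum couplings and rate-distortion codes}\label{sec:def}
\subsection{Preliminaries}
Unless otherwise stated, Hilbert spaces have finite dimension and logarithms are natural.
We denote with $S$ the von Neumann entropy and with $h$ the binary entropy, and we set $g(x)=(x+1)\ln(x+1)-x\ln x$.
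For the standard results of quantum information theory we refer to \cite{wilde}.

Let $\cH$ and $\cK$ be the Hilbert spaces of the source and of the reconstruction, with dimensions $d$ and $d'$.
We adopt the formalism of \cite{dpt}.
An operator $X$ on $\cH$ defines a vector $\dket{X}$ of $\cH\otimes\cH^*$ and a transpose $X^T$ acting on the dual space $\cH^*$, such that $(A\otimes B^T)\dket{X}=\dket{AXB}$.
The canonical purification of a state $\rho$ is
\begin{equation}
\gamma_\rho=\dket{\sqrt{\rho}}\dbra{\sqrt{\rho}}\,,
\end{equation}
and has marginals $\rho$ and $\rho^T$.
We call $\cH^*$ the reference, and in entropies we denote with $A^*$ the collection of all the references.
We fix an operator $C\ge0$ on $\cK\otimes\cH^*$, called the cost operator or distortion observable.

\begin{defn}[$n$-coupling]
An $n$-coupling is a state $\Pi$ of $(\cK\otimes\cH^*)^{\otimes n}$.
Its source $\rho_\Pi$ is the transpose of its marginal on $(\cH^*)^{\otimes n}$, and its target $\sigma_\Pi$ is its marginal on $\cK^{\otimes n}$.
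We denote with $\bar\Pi$ and $\bar\rho_\Pi$ the averages of the $n$ one-copy marginals of $\Pi$ and of $\rho_\Pi$.
The cost per copy and the entropy drop of $\Pi$ are
\begin{equation}
c(\Pi)=\Tr\left[C\,\bar\Pi\right]\,,\qquad \delta(\Pi)=S(\rho_\Pi)-S(\sigma_\Pi)\,.
\end{equation}
\end{defn}
Any $n$-coupling has the form $\Pi=(\Phi\otimes\I)(\gamma_{\rho_\Pi})$ for a quantum channel $\Phi$, called its transport plan.
This is \cite[Proposition 2]{dpt}, whose proof does not require $\cK=\cH$.
We denote with $D_{\min}(\rho)$ the least cost of a $1$-coupling with source $\rho$.
It is a convex function of $\rho$, and $c(\Pi)\ge D_{\min}(\bar\rho_\Pi)$ for any $\Pi$.

\begin{rem}
If different quadratures are allowed on $\cH$ and $\cK$, as in \cite{wirth}, the quadratic costs of \cite{dpt} are as general as ours.
Indeed, let us write $C=-2\sum_{i\ge1}Y_i\otimes X_i^T$ with $X_i$, $Y_i$ self-adjoint, and set $X_0=0$ and $Y_0=(\kappa\,\I-\sum_{i\ge1}Y_i^2)^{1/2}$ with $\kappa$ large.
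Then $\sum_{i\ge0}(Y_i\otimes\I-\I\otimes X_i^T)^2-C$ acts only on the reference, and shifts the cost by a constant that depends only on $\bar\rho_\Pi$.
\end{rem}

\subsection{Codes}
\begin{defn}[rate-distortion function \cite{barnum,wdhw}]
A code of block length $n$ for the source $\rho$ consists of an encoding channel $\mathcal{E}$ from $\cH^{\otimes n}$ to $\mathbb{C}^M$ and a decoding channel $\mathcal{D}$ from $\mathbb{C}^M$ to $\cK^{\otimes n}$.
Its rate is $\frac{1}{n}\ln M$, its coupling is $\Pi=((\mathcal{D}\circ\mathcal{E})\otimes\I)(\gamma_\rho^{\otimes n})$, and its distortion is $c(\Pi)$.
For $D>D_{\min}(\rho)$, we define $R_\rho(D)$ as the infimum of the rates of the codes, of any block length, with distortion at most $D$.
At $D=D_{\min}(\rho)$ we define $R_\rho$ as its right limit.
\end{defn}

\begin{defn}[maximal entropy drop]
For $D\ge D_{\min}(\rho)$ we define
\begin{equation}
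\Theta_\rho(D)=\sup\left\{\frac{\delta(\Pi)}{n}\;:\;n\in\mathbb{N},\ \Pi\text{ an $n$-coupling},\ \bar\rho_\Pi=\rho,\ c(\Pi)\le D\right\}\,.
\end{equation}
\end{defn}
Neither $R_\rho$ nor $\Theta_\rho$ changes if $\cH$ is replaced with the support of $\rho$.

\begin{lem}\label{lem:convex}
The function $(\rho,D)\mapsto\Theta_\rho(D)$ is bounded and midpoint concave.
On $(D_{\min}(\rho),\infty)$, $\Theta_\rho$ is nondecreasing and concave, $R_\rho$ is nonincreasing and convex, and both are continuous.
\begin{proof}
Given an $n$-coupling $\Pi$ and an $n'$-coupling $\Pi'$, the coupling $\Pi^{\otimes n'}\otimes\Pi'^{\otimes n}$ averages their one-copy marginals and their entropy drops per copy.
The same construction applies to codes.
The claim follows since a bounded midpoint concave function is concave and continuous in the interior of its domain.
\end{proof}
\end{lem}

\section{Lossy compression as a transport problem}\label{sec:main}
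\subsection{Converse}
We first show that the environment of the decoder can be measured at no cost.
\begin{lem}\label{lem:env}
Let $\psi$ be a purification of an $n$-coupling $\Pi$, with purifying system split into two parts $E$ and $F$.
Then, there is a finite convex decomposition $\Pi=\sum_xp_x\,\Pi_x$ such that
\begin{equation}
\sum_xp_x\,\delta(\Pi_x)\ge S(\rho_\Pi)-S(A^*E)_\psi\,.
\end{equation}
\begin{proof}
We measure $F$ in an orthonormal basis.
Let $p_x$ be the probability of the outcome $x$, $\psi_x$ the conditional state and $\Pi_x$ its marginal.
Since $\psi_x$ is pure, $S(\sigma_{\Pi_x})=S(A^*E)_{\psi_x}$, hence $\delta(\Pi_x)=-S(E|A^*)_{\psi_x}$.
The concavity of the conditional entropy gives $\sum_xp_x\,\delta(\Pi_x)\ge-S(E|A^*)_\psi$, which is the claim.
\end{proof}
\end{lem}

We say that $\Pi$ has \emph{rank at most $M$} if it has a purification as above with Schmidt rank at most $M$ between $A^*E$ and the remaining systems.
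This holds for the coupling of a code with message $\mathbb{C}^M$, where $E$ and $F$ are the environments of the encoder and of the decoder.

\begin{prop}\label{prop:converse}
Let $\Pi$ be an $n$-coupling of rank at most $M$ such that $\bar\rho_\Pi\le(1+\epsilon)\,\rho$ for some $\epsilon\ge0$.
Then, for any $D>c(\Pi)+\epsilon\,\|C\|$,
\begin{equation}
\frac{S(\rho_\Pi)-\ln M}{n}\le(1+\epsilon)\,\Theta_\rho(D)\,.
\end{equation}
\begin{proof}
Let $\{p_x,\Pi_x\}$ be as in Lemma~\ref{lem:env}, so that $\sum_xp_x\,\delta(\Pi_x)\ge S(\rho_\Pi)-\ln M$.
For $N\in\mathbb{N}$ we set
\begin{equation}
N_x=\lfloor Np_x\rfloor\,,\qquad L=\lceil(1+\epsilon)\,Nn\rceil+1\,,\qquad L'=L-n\sum_xN_x\ge1\,.
\end{equation}
Since $n\sum_xN_x\,\bar\rho_{\Pi_x}\le L\,\rho$, the operator $\rho'=(L\,\rho-n\sum_xN_x\,\bar\rho_{\Pi_x})/L'$ is a state.
Let $|0\rangle$ be any unit vector of $\cK$.
The $L$-coupling
\begin{equation}
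\Pi'=\bigotimes_x\Pi_x^{\otimes N_x}\otimes\left(|0\rangle\langle0|\otimes\rho'^{\,T}\right)^{\otimes L'}
\end{equation}
satisfies
\begin{equation}
\bar\rho_{\Pi'}=\rho\,,\qquad\delta(\Pi')\ge\sum_xN_x\,\delta(\Pi_x)\,,\qquad L\,c(\Pi')\le Nn\,c(\Pi)+L'\,\|C\|\,.
\end{equation}
For $N\to\infty$ we have $Nn/L\to1/(1+\epsilon)$ and $L'/L\to\epsilon/(1+\epsilon)$.
Therefore, eventually $c(\Pi')\le D$ and $\Theta_\rho(D)\ge\delta(\Pi')/L$, and the claim follows in the limit.
\end{proof}
\end{prop}

\subsection{Achievability}
The following lemma states that subtracting from a product state a small multiple of a state with the same marginals has no effect at first order, either on the entropy or on the correlations of each copy with its reference.

\begin{lem}\label{lem:second}
Let $\rho$ be faithful, and let $\tau$ be a state of $\cH^{\otimes k}$ whose one-copy marginals are all equal to $\rho$.
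For small $p>0$,
\begin{equation}
\omega_p=\frac{\rho^{\otimes k}-p\,\tau}{1-p}
\end{equation}
is a state whose one-copy marginals are all equal to $\rho$.
Let $\gamma_p^{(j)}$ be the marginal of $\gamma_{\omega_p}$ on the $j$-th copy of $\cH\otimes\cH^*$.
Then, for $p\to0$,
\begin{equation}
S(\omega_p)=k\,S(\rho)+O(p^2)\,,\qquad\big\|\gamma_p^{(j)}-\gamma_\rho\big\|_1=O(p^2)\,.
\end{equation}
\begin{proof}
Let $\Omega=\rho^{\otimes k}$.
We have $\omega_p=\Omega+p\,X+O(p^2)$, where all the one-copy marginals of $X=\Omega-\tau$ vanish.
Since $\Omega$ is faithful, the entropy and the square root are smooth near $\Omega$.
The derivative of the entropy at $p=0$ is $-\Tr[X\ln\Omega]$, which vanishes because $\ln\Omega$ is a sum of one-copy operators.
Moreover,
\begin{equation}\label{eq:Y}
\sqrt{\omega_p}=\sqrt{\Omega}+p\,Y+O(p^2)\,,\qquad Y\sqrt{\Omega}+\sqrt{\Omega}\,Y=X\,.
\end{equation}
Without loss of generality $j=1$.
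Let $Y_1=\Tr_{2,\ldots,k}\big[Y\big(\I\otimes\sqrt{\rho}^{\,\otimes(k-1)}\big)\big]$.
Tracing out the last $k-1$ copies in the second identity of \eqref{eq:Y} gives $Y_1\sqrt{\rho}+\sqrt{\rho}\,Y_1=0$, hence $Y_1=0$.
The derivative of $\gamma_p^{(1)}$ at $p=0$ is $\dket{Y_1}\dbra{\sqrt{\rho}}+\dket{\sqrt{\rho}}\dbra{Y_1}=0$, and the claim follows.
\end{proof}
\end{lem}

\begin{prop}\label{prop:achieve}
Let $\rho$ be faithful and $\lambda\ge0$, and let $f$ be the infimum over all the codes for $\rho$ of the rate plus $\lambda$ times the distortion.
Then, any $k$-coupling $\Pi$ with $\bar\rho_\Pi=\rho$ satisfies
\begin{equation}
f\le S(\rho)-\frac{\delta(\Pi)}{k}+\lambda\,c(\Pi)\,.
\end{equation}
\begin{proof}
Let $\Pi_1,\ldots,\Pi_k$ be the cyclic shifts of $\Pi$, with sources $\tau_1,\ldots,\tau_k$ and transport plans $\Phi_1,\ldots,\Phi_k$.
All the one-copy marginals of $\tau=\frac{1}{k}\sum_{x=1}^k\tau_x$ are equal to $\rho$.
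Let $\tau_0=\omega_p$ be as in Lemma~\ref{lem:second}, and let $p_0=1-p$ and $p_1=\cdots=p_k=p/k$.
Then $\rho^{\otimes k}=\sum_{x=0}^kp_x\,\tau_x$, and the Holevo information of this ensemble is
\begin{equation}\label{eq:chi}
\chi=k\,S(\rho)-p\,S(\rho_\Pi)-(1-p)\,S(\omega_p)=p\left(k\,S(\rho)-S(\rho_\Pi)\right)+O(p^2)\,.
\end{equation}
We fix an arbitrary auxiliary code for $\rho$, with block length $L$, rate $r$ and distortion $u$.
We also fix $0<\epsilon<\min_xp_x$, and build a new code that acts on $N$ blocks of $k$ copies each.

The encoder first applies the instrument of Lemma~\ref{lem:label} of Appendix~\ref{sec:app} and sends its outcome, which takes $\lceil e^{N(\chi+\epsilon)}\rceil$ values.
On average over the random codebook of that lemma, and up to an error in trace norm that vanishes for $N\to\infty$, the situation is now the following.
Both parties know a label for each block, the labels are independent with distribution $\{p_x\}$, and, given the labels, the blocks are independent and each block with label $x$ is in the state $\gamma_{\tau_x}$ jointly with its reference.

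Let $N_x=\lfloor(p_x-\epsilon)N\rfloor$ for $x\ge1$ and $N_0=L\lfloor(p_0-\epsilon)N/L\rfloor$.
With probability tending to one, each label $x$ occurs at least $N_x$ times.
In this case the parties process the first $N_x$ blocks with label $x$ as follows, and in all the other cases and blocks the decoder outputs a fixed state.
\begin{itemize}
\item For $x\ge1$, the encoder applies $\Phi_x$ to each block, which produces $\Pi_x^{\otimes N_x}$.
It sends the targets with Schumacher compression \cite{schumacher} in dimension $\lceil e^{N_x(S(\sigma_\Pi)+\epsilon)}\rceil$.
The joint state of targets and references changes by $o(1)$ in trace norm.
\item For $x=0$, the blocks are arranged in groups of $L$.
For each group and each $j=1,\ldots,k$, the parties apply the auxiliary code to the $j$-th copies of the $L$ blocks.
\end{itemize}
In the second case, the input of the auxiliary code and its references are in the state $(\gamma_p^{(j)})^{\otimes L}$.
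The cost at a given position depends only on the joint state of the $L$ inputs and of the reference of that position.
This state is $\gamma_p^{(j)}\otimes\rho^{\otimes(L-1)}$, while the auxiliary code was designed for $\gamma_\rho\otimes\rho^{\otimes(L-1)}$.
From Lemma~\ref{lem:second}, the distortion on these copies is at most $u+O(p^2)$, where the error \emph{does not depend on the auxiliary code}.

The rate of the new code does not depend on the codebook, and we choose a codebook whose distortion does not exceed the average.
Letting $N\to\infty$ and then $\epsilon\to0$ we get
\begin{align}
f&\le\frac{\chi+p\,S(\sigma_\Pi)}{k}+p\,\lambda\,c(\Pi)+(1-p)(r+\lambda\,u)+O(p^2)\nonumber\\
&=p\left(S(\rho)-\frac{\delta(\Pi)}{k}+\lambda\,c(\Pi)\right)+(1-p)(r+\lambda\,u)+O(p^2)\,,
\end{align}
where we have used \eqref{eq:chi}.
The infimum over the auxiliary code replaces $r+\lambda\,u$ with $f$.
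The claim follows by subtracting $(1-p)f$, dividing by $p$ and letting $p\to0$.
\end{proof}
\end{prop}

We can now prove our main result.
\begin{thm}[transport formula]\label{thm:main}
For any source $\rho$, any cost operator $C$ and any $D>D_{\min}(\rho)$,
\begin{equation}
R_\rho(D)=S(\rho)-\Theta_\rho(D)\,.
\end{equation}
\begin{proof}
We can assume that $\rho$ is faithful.
Proposition~\ref{prop:converse} with $\epsilon=0$ implies that any code with distortion at most $D$ has rate at least $S(\rho)-\Theta_\rho(D')$ for any $D'>D$.
Since $\Theta_\rho$ is continuous at $D$, we get $R_\rho(D)\ge S(\rho)-\Theta_\rho(D)$.

Conversely, let $-\lambda\le0$ be a subgradient of $R_\rho$ at $D$.
Any code with rate $r$ and distortion $u$ satisfies $r\ge R_\rho(u)\ge R_\rho(D)-\lambda\,(u-D)$, hence $f\ge R_\rho(D)+\lambda D$.
Proposition~\ref{prop:achieve} then gives $R_\rho(D)\le S(\rho)-\delta(\Pi)/k$ for any $k$-coupling with $\bar\rho_\Pi=\rho$ and $c(\Pi)\le D$, and the claim follows.
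\end{proof}
\end{thm}

\subsection{Strong converse}
Let $C_i$ be the cost operator of the $i$-th copy, let $\bar C=\frac{1}{n}\sum_{i=1}^nC_i$, and let $P_D$ be the spectral projector of $\bar C$ for the interval $[0,D]$.
For $D>D_{\min}(\rho)$ and any rate above $R_\rho(D)$, repeating a code with distortion strictly less than $D$ makes $\Tr[\Pi\,P_D]$ tend to one.
We show that below $R_\rho(D)$ this probability is exponentially small.
The proof is a change of measure in the spirit of \cite{tyagi}, performed with a polynomial filter as in \cite{osborne,aklv}.
It works because Proposition~\ref{prop:converse} does not require the source to be a tensor power.

\begin{thm}[exponential strong converse]\label{thm:strong}
Let $\rho$ be faithful, $D>D_{\min}(\rho)$ and $r<R_\rho(D)$.
Then, there exists $\alpha>0$ such that, for all sufficiently large $n$, the coupling $\Pi$ of any code with block length $n$ and rate at most $r$ satisfies
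\begin{equation}
\Tr\left[\Pi\,P_D\right]\le e^{-\alpha n}\,.
\end{equation}
\begin{proof}
If $D\ge\|C\|$ then $R_\rho(D)=0$ and there is no such code.
We can therefore rescale $C$ and $D$ so that $D<\|C\|=\frac{1}{2}$.
Let $0<\beta<\frac{1}{4}$, $n\ge1/\beta$ and $\ell=\lceil\beta n\rceil\le2\beta n$, and suppose that a code of rate at most $r$ has $\Tr[\Pi\,P_D]>e^{-\beta^2n}$.
Let $|\psi\rangle$ be the purification of $\Pi$ given by the environments of encoder and decoder, and let $\Pi'$ be the marginal of the unit vector
\begin{equation}
|\phi\rangle=\frac{(\I-\bar C)^\ell|\psi\rangle}{\sqrt{Z}}\,,\qquad Z\ge e^{-\beta^2n}(1-D)^{2\ell}\ge e^{-\beta^2n}\,4^{-\ell}\,.
\end{equation}
Jensen's inequality gives $(1-c(\Pi'))^{-2\ell}\le\langle\phi|(\I-\bar C)^{-2\ell}|\phi\rangle=1/Z$.
Hence $1-c(\Pi')\ge(1-D)\,e^{-\beta/2}$, and
\begin{equation}\label{eq:s1}
c(\Pi')\le D+\beta/2\,.
\end{equation}

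Expanding the power, we can write $(\I-\bar C)^\ell=\sum_Tw_T\,O_T$, where $T$ runs over the sets of $\ell$ copies, $w$ is a probability distribution and $O_T$ is a contraction that acts only on the copies in $T$.
Each $O_T$ is a sum of at most $d^{2\ell}$ products of an operator on the targets and an operator on the references.
Therefore, $\Pi'$ has rank at most $M'$, where
\begin{equation}\label{eq:s2}
\frac{\ln M'}{n}\le r+\frac{1}{n}\ln\left(\binom{n}{\ell}d^{2\ell}\right)\le r+h(2\beta)+4\beta\ln d\,.
\end{equation}

By convexity, $Z\,|\phi\rangle\langle\phi|\le\sum_Tw_T\,O_T|\psi\rangle\langle\psi|O_T^\dag$.
Let $X_T$ be the marginal of $O_T|\psi\rangle\langle\psi|O_T^\dag$ on the references.
Since $O_T$ is a contraction, the partial trace of $X_T$ over the copies in $T$ is at most $(\rho^T)^{\otimes(n-\ell)}$.
Any positive operator $X$ on a bipartite space whose first factor has dimension $d_1$ satisfies $X\le d_1\,\I\otimes\Tr_1X$, as is seen by averaging over the $d_1^2$ discrete Weyl operators.
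Hence $X_T\le(d/\mu)^\ell(\rho^T)^{\otimes n}$, where $\mu$ is the least eigenvalue of $\rho$, and
\begin{equation}
\rho_{\Pi'}\le e^{n\eta}\,\rho^{\otimes n}\,,\qquad\eta=\beta^2+2\beta\ln\frac{4d}{\mu}\,.
\end{equation}
Since $S(\rho_{\Pi'})\le n\,S(\bar\rho_{\Pi'})$, the relative entropies satisfy
\begin{equation}
n\,S(\bar\rho_{\Pi'}\|\rho)\le S(\rho_{\Pi'}\|\rho^{\otimes n})\le n\,\eta\,.
\end{equation}
Pinsker's inequality gives $\|\bar\rho_{\Pi'}-\rho\|_1\le\sqrt{2\eta}$.
With $\epsilon=\sqrt{2\eta}/\mu$ we then have
\begin{equation}\label{eq:s3}
\bar\rho_{\Pi'}\le(1+\epsilon)\,\rho\,,\qquad\frac{S(\rho_{\Pi'})}{n}\ge-\Tr[\bar\rho_{\Pi'}\ln\rho]-\eta\ge S(\rho)+\sqrt{2\eta}\,\ln\mu-\eta\,.
\end{equation}
Proposition~\ref{prop:converse}, together with \eqref{eq:s1}, \eqref{eq:s2} and \eqref{eq:s3}, implies
\begin{equation}
S(\rho)-r+\sqrt{2\eta}\,\ln\mu-\eta-h(2\beta)-4\beta\ln d\le(1+\epsilon)\,\Theta_\rho(D+\beta+\epsilon)\,.
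\end{equation}
This inequality does not involve $n$, and for $\beta\to0$ it becomes $r\ge R_\rho(D)$.
It is therefore false for some $\beta>0$, and the claim follows with $\alpha=\beta^2$.
\end{proof}
\end{thm}

\section{Connection with the quantum capacity}\label{sec:Q}
The coherent information of a channel for a given input is the entropy of the output minus the entropy of the environment.
The quantum capacity $Q(\cN)$ is the supremum, over $n$ and over the inputs, of $1/n$ times the coherent information of $\cN^{\otimes n}$ \cite{devetak,wilde}.
The entropy drop $\delta(\Pi)$ is thus the coherent information, for the input $\Pi$, of the channel that keeps the references and discards the targets.

\subsection{From channels to sources}
Let $\cN$ be any channel.
We identify its output space with $\cH^*$ and its environment with $\cK$, and denote with $V$ its Stinespring isometry into $\cK\otimes\cH^*$.
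We define
\begin{equation}\label{eq:CN}
C=\I-VV^\dag\,.
\end{equation}
The $n$-couplings with zero cost are exactly the images under $V^{\otimes n}$ of the inputs of $\cN^{\otimes n}$, and their entropy drop is the coherent information of the input.
Let $\mathcal{O}$ be the set of the states $\rho$ such that $\rho^T$ is an output of $\cN$, that is, such that $D_{\min}(\rho)=0$.

\begin{thm}[capacity as compression gain]\label{thm:QtoR}
For the cost \eqref{eq:CN} and any $D>0$,
\begin{equation}\label{eq:QR}
Q(\cN)\le\sup_{\rho\in\mathcal{O}}\left(S(\rho)-R_\rho(D)\right)\le Q(\cN)+4\sqrt{D}\,\ln(dd')+2\,g\big(2\sqrt{D}\big)\,.
\end{equation}
Moreover,
\begin{equation}\label{eq:QR0}
Q(\cN)=\sup_{\rho\in\mathcal{O}}\left(S(\rho)-R_\rho(0)\right)\,.
\end{equation}
\begin{proof}
By the remarks above, $Q(\cN)=\sup_{\rho\in\mathcal{O}}\Theta_\rho(0)$.
Theorem~\ref{thm:main} gives
\begin{equation}\label{eq:theta0}
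\Theta_\rho(0)\le S(\rho)-R_\rho(0)\le S(\rho)-R_\rho(D)=\Theta_\rho(D)\,,
\end{equation}
so it is sufficient to prove the upper bound in \eqref{eq:QR} for $\Theta_\rho(D)$.

Let $\Pi$ be an $n$-coupling with $c(\Pi)\le D$, and let $c_i=\Tr[C_i\,\Pi]$.
We fix a $1$-coupling $\omega$ with zero cost and consider the channel
\begin{equation}
X\mapsto VV^\dag\,X\,VV^\dag+\Tr[C\,X]\,\omega\,.
\end{equation}
Let $\Pi^{(i)}$ be obtained from $\Pi$ by applying this channel to each of the first $i$ copies.
The gentle measurement lemma gives $\frac{1}{2}\|\Pi^{(i)}-\Pi^{(i-1)}\|_1\le\sqrt{c_i}+c_i/2\le2\sqrt{c_i}$.
The two states coincide when the $i$-th copy is traced out.
Therefore, the difference between the entropies of their sources is a difference between conditional entropies of the $i$-th copy given the others, and the same holds for the targets.
The conditional entropies of a system of dimension $d$ in two states at trace distance at most $\epsilon$ differ by at most $2\epsilon\ln d+g(\epsilon)$ \cite{winter16}, hence
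\begin{equation}
\delta(\Pi^{(i-1)})-\delta(\Pi^{(i)})\le4\sqrt{c_i}\,\ln(dd')+2\,g\big(2\sqrt{c_i}\big)\,.
\end{equation}
The right-hand side is concave and increasing in $c_i$.
Since $\Pi^{(n)}$ has zero cost, $\delta(\Pi^{(n)})\le n\,Q(\cN)$, and the claim follows summing over $i$.
\end{proof}
\end{thm}

Schumacher compression followed by a plan of minimal cost shows that $R_\rho\le S(\rho)$.
We call a source with $D_{\min}(\rho)=0$ \emph{incompressible} if $R_\rho(0)=S(\rho)$.
The optimal transport cost is additive with respect to the tensor product \cite[Proposition 5]{dpt}, but the optimal rate is not.

\begin{cor}[superactivation]\label{cor:super}
There exist two incompressible sources $\rho_1$ and $\rho_2$, with cost operators $C^{(1)}$ and $C^{(2)}$, such that for the cost $C^{(1)}\otimes\I+\I\otimes C^{(2)}$
\begin{equation}
R_{\rho_1\otimes\rho_2}(0)<S(\rho_1)+S(\rho_2)=R_{\rho_1}(0)+R_{\rho_2}(0)\,.
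\end{equation}
\begin{proof}
There exist channels $\cN_1$ and $\cN_2$ with zero quantum capacity such that $\cN_1\otimes\cN_2$ has an input with positive coherent information \cite{smithyard}.
Let $C^{(1)}$ and $C^{(2)}$ be the associated costs \eqref{eq:CN}, let $\Pi$ be the image of that input under the two Stinespring isometries, and let $\rho_1$ and $\rho_2$ be the marginals of $\rho_\Pi$.
Both sources are incompressible from \eqref{eq:QR0}.
We regard $\Pi\otimes\Pi$ as a $2$-coupling for the joint problem, pairing the first subsystem of each factor with the second subsystem of the other factor.
This coupling has zero cost, average source $\rho_1\otimes\rho_2$ and entropy drop $2\,\delta(\Pi)$.
Theorem~\ref{thm:main} then gives $R_{\rho_1\otimes\rho_2}(0)\le S(\rho_1)+S(\rho_2)-\delta(\Pi)$, with $\delta(\Pi)>0$.
\end{proof}
\end{cor}

The entanglement of purification $E_P(\Pi)$ is the infimum of $S(A^*E)_\psi$ over the purifications of Lemma~\ref{lem:env}.
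The formula of \cite{dhw} is the limit for $k\to\infty$ of the minimum of $E_P(\Pi)/k$ over the $k$-couplings with source $\rho^{\otimes k}$ and cost at most $D$.

\begin{cor}[unbounded block length]\label{cor:unbounded}
For any $n\in\mathbb{N}$ there exist a source and a cost with $R_\rho(0)<S(\rho)$ such that, for any $k\le n$, every $k$-coupling with source $\rho^{\otimes k}$ and zero cost has $E_P(\Pi)\ge k\,S(\rho)$.
\begin{proof}
There exists a channel $\cN$ with $Q(\cN)>0$ such that $\cN^{\otimes n}$, and hence $\cN^{\otimes k}$ for $k\le n$, has no input with positive coherent information \cite{cubitt}.
From \eqref{eq:QR0}, some $\rho\in\mathcal{O}$ has $R_\rho(0)<S(\rho)$.
If $\Pi$ has zero cost, then so do the couplings $\Pi_x$ of Lemma~\ref{lem:env}.
Hence $\delta(\Pi_x)\le0$ and $S(A^*E)_\psi\ge k\,S(\rho)$.
\end{proof}
\end{cor}

\begin{cor}[a single qubit]\label{cor:depol}
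Let $\cN$ be a qubit depolarizing channel.
For the cost \eqref{eq:CN}, the maximally mixed qubit has $R_{\I/2}(0)=\ln2-Q(\cN)$.
\begin{proof}
Given an input of $\cN^{\otimes n}$, we take the tensor product of its conjugates by $P^{\otimes n}$, where $P$ runs over the four Pauli operators, including the identity.
By covariance the coherent information per use does not change, and the average output becomes $\I/2$.
Hence $\Theta_{\I/2}(0)=Q(\cN)$, and the claim follows from \eqref{eq:theta0} and \eqref{eq:QR0}.
\end{proof}
\end{cor}
The coherent information of the depolarizing channel is superadditive \cite{dss}, and determining its capacity is a long-standing problem.

\subsection{From sources to channels}
For any self-adjoint operator $W$ on $\cK\otimes\cH^*$, let
\begin{equation}
\Lambda(W)=\sup_{n,\,\Pi}\left(\frac{\delta(\Pi)}{n}+\Tr\left[W\,\bar\Pi\right]\right)\,,
\end{equation}
where $\Pi$ runs over all the $n$-couplings.
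Adding a multiple of the identity to $W$ shifts $\Lambda$ by a constant, so it is sufficient to evaluate $\Lambda$ for $0\le W\le w\,\I$ with $w>0$.
We do this by adapting Shor's channel extension \cite{shor} to the coherent information.
For any integer $K\ge e^w$, let $q=w/\ln K$, and let $\cN_K$ be the following channel with input space $\cK\otimes\cH^*\otimes\mathbb{C}^K$, which also outputs a classical flag.
\begin{itemize}
\item With probability $1-q$ the flag is $0$, $\cK$ is discarded and $\cH^*$ is transmitted.
\item With probability $q$ the system $\cK\otimes\cH^*$ is measured with the POVM $\{W/w,\,\I-W/w\}$ and discarded, and the flag is the outcome, $1$ or $2$ respectively.
\item The register $\mathbb{C}^K$ is transmitted intact if the flag is $1$, and completely dephased otherwise.
\end{itemize}

\begin{thm}[compression gain from capacities]\label{thm:RtoQ}
For any faithful $\rho$ and any $D>D_{\min}(\rho)$,
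\begin{equation}\label{eq:legendre}
S(\rho)-R_\rho(D)=\min_{\lambda\ge0,\;G=G^\dag}\left(\Lambda\left(-\lambda\,C-\I\otimes G^T\right)+\lambda D+\Tr[G\rho]\right)\,.
\end{equation}
Moreover, for any $0\le W\le w\,\I$,
\begin{equation}\label{eq:ext}
\left|\Lambda(W)-Q(\cN_K)\right|\le\frac{w\ln(2d^2)}{\ln K}\,.
\end{equation}
\begin{proof}
The left-hand side of \eqref{eq:legendre} is $\Theta_\rho(D)$, and the inequality $\le$ follows from the definitions.
Since $D_{\min}$ is continuous at $\rho$, the point $(\rho,D)$ is interior to the domain of $\Theta$.
From Lemma~\ref{lem:convex}, there exist $G$ and $\lambda\ge0$ such that
\begin{equation}
\Theta_{\rho'}(D')\le\Theta_\rho(D)+\Tr[G\,(\rho'-\rho)]+\lambda\,(D'-D)
\end{equation}
for any interior point $(\rho',D')$.
The inequality extends to the boundary by midpoint concavity, since the midpoint between $(\rho,D)$ and a boundary point is interior.
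Choosing $(\rho',D')=(\bar\rho_\Pi,c(\Pi))$ and taking the supremum over $\Pi$ gives \eqref{eq:legendre}.

Let us prove \eqref{eq:ext}.
We consider an input of $\cN_K^{\otimes n}$ with marginal $\Pi$ on $(\cK\otimes\cH^*)^{\otimes n}$ and with purifying system $P$.
Its coherent information $I_c$ is minus the entropy of $P$ conditioned on the output.
Let $T$ be the set of the uses with nonzero flag, which is independent of the input and has expected size $nq$.
Let $Y$ be the flags of these uses, and let $A^*_{T^c}$ be the transmitted references.
The expected number of flags equal to $1$ is $n\,\Tr[W\bar\Pi]/\ln K$.
Denoting with $X$ the $n$ registers $\mathbb{C}^K$ after complete dephasing, we have
\begin{align}
I_c&\overset{\textnormal{(a)}}{\le}-S(P|X\,Y\,T\,A^*_{T^c})+n\,\Tr[W\bar\Pi]\nonumber\\
&\overset{\textnormal{(b)}}{\le}-S(P|X\,A^*)+n\,\Tr[W\bar\Pi]+nq\ln2\nonumber\\
&\overset{\textnormal{(c)}}{=}\sum_xp_x\left(\delta(\Pi_x)+n\,\Tr[W\bar\Pi_x]\right)+nq\ln2\le n\,\Lambda(W)+nq\ln2\,.
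\end{align}
Here (a) holds because dephasing one register raises any entropy by an amount between $0$ and $\ln K$.
In (b) we have removed the $|T|$ classical bits $Y$, and then added the missing references to the conditioning using strong subadditivity.
In (c), $p_x$ is the probability of $X=x$ and $\Pi_x$ is the conditional coupling, which is purified by $P$.

Conversely, we choose the input $\Pi\otimes(\I/K)^{\otimes n}$, and let $P$ purify $\Pi$ alone.
Each intact register contributes $\ln K$ to the coherent information, and each dephased register contributes zero.
Hence
\begin{equation}
I_c=-S(P|Y\,T\,A^*_{T^c})+n\,\Tr[W\bar\Pi]\ge\delta(\Pi)+n\,\Tr[W\bar\Pi]-2nq\ln d\,,
\end{equation}
since removing $Y$ from the conditioning cannot decrease the conditional entropy, and adding $|T|$ references decreases it by at most $2|T|\ln d$.
The claim follows.
\end{proof}
\end{thm}

\section{A quantum Shannon lower bound}\label{sec:SLB}
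Shannon's lower bound estimates $H(X|Y)$ in \eqref{eq:classical} with the logarithmic loss of a test channel from $Y$ to $X$.
We show that this estimate holds for $\delta(\Pi)$ if the test channel measures the target and prepares a state of the source.
The proof combines the reduction criterion \cite{horodecki,cerf} with the operator monotonicity of the logarithm, a combination that was used in \cite{cerf} to study the conditional entropy of separable states.

\begin{defn}[test operator]
Let $\cH$ and $\cK$ be separable Hilbert spaces.
A test operator is an operator on $\cK\otimes\cH^*$ of the form
\begin{equation}
J=\int|\phi_x\rangle\langle\phi_x|\otimes\tau_x^T\,\mathrm{d}\nu(x)\,,\qquad\int|\phi_x\rangle\langle\phi_x|\,\mathrm{d}\nu(x)=\I\,,
\end{equation}
where the $\tau_x$ are states of $\cH$ and the integrals converge weakly.
\end{defn}
Any test operator satisfies $0\le J\le\I$, and tensor products of test operators are test operators.

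\begin{thm}[quantum Shannon lower bound]\label{thm:SLB}
Let $\cH$ and $\cK$ be separable, and let $J$ be a test operator.
Any $1$-coupling with $S(\sigma_\Pi)<\infty$ satisfies
\begin{equation}\label{eq:test}
S(\rho_\Pi)\le S(\sigma_\Pi)-\Tr[\Pi\ln J]\,.
\end{equation}
In finite dimension, for any $D>D_{\min}(\rho)$,
\begin{equation}\label{eq:SLB}
R_\rho(D)\ge S(\rho)+\inf\left\{\Tr[\Pi\ln J]\;:\;\Pi\text{ a $1$-coupling},\ \rho_\Pi=\rho,\ c(\Pi)\le D\right\}\,.
\end{equation}
\begin{proof}
Let $0<\epsilon<1$, and let $\sigma\ge(1-\epsilon)\,\sigma_\Pi$ be a faithful state that commutes with $\sigma_\Pi$.
With $\omega$ any faithful state of $\cH$, let
\begin{equation}
\tau=\int\langle\phi_x|\sigma|\phi_x\rangle\,\tau_x\,\mathrm{d}\nu(x)+\epsilon\,\omega\,,\qquad\Tr\,\tau=1+\epsilon\,.
\end{equation}
The Cauchy--Schwarz inequality gives $|\phi_x\rangle\langle\phi_x|\le\langle\phi_x|\sigma|\phi_x\rangle\,\sigma^{-1}$.
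Therefore,
\begin{equation}
J\le B=\sigma^{-1}\otimes\tau^T
\end{equation}
as quadratic forms on the span of a product eigenbasis of $B$, which is a form core.
Hence $(B+s)^{-1}\le(J+s)^{-1}$ for any $s>0$.
Integrating over $s\ge t$ gives $\Tr[\Pi\ln(J+t)]\le\Tr[\Pi\ln(B+t)]$, and the right-hand side is finite since $-\Tr[\sigma_\Pi\ln\sigma]<\infty$.
By monotone convergence for $t\to0$,
\begin{equation}
\Tr[\Pi\ln J]\le-\Tr[\sigma_\Pi\ln\sigma]+\Tr[\rho_\Pi\ln\tau]\le S(\sigma_\Pi)-S(\rho_\Pi)+\ln\frac{1+\epsilon}{1-\epsilon}\,,
\end{equation}
which proves \eqref{eq:test}.
Applying \eqref{eq:test} to $J^{\otimes n}$, any $n$-coupling satisfies $\delta(\Pi)\le-n\,\Tr[\bar\Pi\ln J]$, and \eqref{eq:SLB} follows from Theorem~\ref{thm:main}.
\end{proof}
\end{thm}

\subsection{The isotropic source}
The basic example of the theory \cite{devetakberger,wdhw} is the source $\rho=\I/d$ with $\cK=\cH$ and with the entanglement-fidelity cost $C=\I-\gamma_\rho$.
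For $d=2$, this is $1/8$ of the quadratic cost of \cite{dpt} with the Pauli matrices as quadratures.

\begin{cor}[isotropic source]\label{cor:iso}
The isotropic source satisfies
\begin{equation}\label{eq:isolow}
R_\rho(D)\ge\begin{cases}\ln d-D\ln(d+1)&0<D\le1-1/d\,,\\2\ln d-h(D)-D\ln(d^2-1)&1-1/d\le D\le1-1/d^2\,.\end{cases}
\end{equation}
For $d=2$ and $0<D\le3/4$,
\begin{equation}\label{eq:isoup}
\frac{R_\rho(D)}{\ln2}\le\max\left\{1-1.4484\,D,\;0.858\left(\tfrac{3}{4}-D\right)\right\}\,,
\end{equation}
and the two bounds differ by less than $0.07$ qubits.
\begin{proof}
Let $\nu$ be $d$ times the uniform probability measure on the unit vectors $\phi$, and let $\tau_\phi=s\,|\phi\rangle\langle\phi|+(1-s)\,\I/d$ with $0\le s\le1$.
The associated test operators are
\begin{equation}
J=s\,\frac{\I+d\,\gamma_\rho}{d+1}+(1-s)\,\frac{\I}{d}=d\,(1-t)\,\gamma_\rho+\frac{d\,t}{d^2-1}\,C\,,
\end{equation}
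where $t$ ranges over $[1-1/d,\,1-1/d^2]$.
Since $\Tr[\Pi\ln J]$ is a nonincreasing affine function of $c(\Pi)$, \eqref{eq:isolow} follows from \eqref{eq:SLB} with $t=\max\{D,\,1-1/d\}$.

Let now $d=2$.
For $a,b\ge0$ with $a+b\le1$, we consider
\begin{equation}
\Pi=\dket{X_0}\dbra{X_0}+\dket{X_1}\dbra{X_1}\,,
\end{equation}
where $X_0=\sqrt{a}\,|0\rangle\langle0|+\sqrt{b}\,|1\rangle\langle1|$ and $X_1=\sqrt{1-a-b}\,|0\rangle\langle1|$.
This coupling has entropy drop $h(a)-h(b)$.
Its tensor product with its bit-flipped version has average source $\I/2$, so Theorem~\ref{thm:main} gives
\begin{equation}
R_\rho\left(1-\tfrac{1}{2}\big(\sqrt{a}+\sqrt{b}\big)^2\right)\le\ln2-h(a)+h(b)\,.
\end{equation}
The choice $a=0.64$, $b=0.0081$ gives $R_\rho(0.60395)\le0.125235\,\ln2$.
Since $R_\rho\le\ln2$ and $R_\rho(3/4)=0$, \eqref{eq:isoup} follows by convexity.

On $(0,1/2]$ the gap between the bounds is increasing.
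On $[1/2,3/4]$ we use $h(D)/\ln2+yD\le\log_2(1+2^y)$.
The two affine functions in \eqref{eq:isoup} exceed the lower bound by at most
\begin{equation}
\log_2\left(1+3\cdot2^{-1.4484}\right)-1<0.07\,,\qquad\log_2\left(1+3\cdot2^{-0.858}\right)-1.3565<0.06\,,
\end{equation}
respectively.
\end{proof}
\end{cor}
For $d=2$ and $D=1/4$, the optimal rate lies between $0.603$ and $0.638$ qubits, while the entanglement-assisted and classically assisted lower bounds of \cite{wdhw} give $0.396$ and $0.355$.
The second line of \eqref{eq:isolow} is twice the entanglement-assisted rate.

\subsection{Quantum Gaussian systems}
Let $\cH=\cK=L^2(\mathbb{R}^m)$, with ladder operators $a_i$, displacement operators $U(z)$ and coherent states $|z\rangle=U(z)|0\rangle$.
The cost operator of \cite{dpt} is
\begin{equation}
C=\sum_{i=1}^m\left(a_i\otimes\I-\I\otimes a_i^T\right)^\dag\left(a_i\otimes\I-\I\otimes a_i^T\right)\,.
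\end{equation}
The squared quantum Wasserstein distance $\mathcal{W}(\rho,\sigma)^2$ is the least cost of a coupling with source $\rho$ and target $\sigma$, and is symmetric in its arguments.
Continuity bounds for the entropy are known for the classical Wasserstein distance under regularity assumptions \cite{polyanskiy}, and for the quantum distance of order $1$ on spin systems \cite{dmtl}.
For $\mathcal{W}$, no regularity is needed.

\begin{thm}[entropy and Wasserstein distance]\label{thm:gauss}
Let $\theta(x)=x$ for $0\le x\le1$ and $\theta(x)=1+\ln x$ for $x\ge1$.
Any two states $\rho$, $\sigma$ with finite energy satisfy
\begin{equation}\label{eq:gauss}
|S(\rho)-S(\sigma)|\le m\,\theta\!\left(\frac{\mathcal{W}(\rho,\sigma)^2}{m}\right)\le\mathcal{W}(\rho,\sigma)^2\,,
\end{equation}
and the constant $1$ in front of the last term is optimal.
Moreover, any code for $\rho$ with distortion at most $D$ has rate at least $S(\rho)-m\,\theta(D/m)$.
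\begin{proof}
The map $\dket{X}\mapsto\hat X(v)=\Tr[X\,U(v)^\dag]$ extends to a unitary operator from $\cH\otimes\cH^*$ to $L^2(\mathbb{C}^m,\mathrm{d}v/\pi^m)$.
It turns $a_i\otimes\I-\I\otimes a_i^T$ into the multiplication by $v_i$, hence $C$ into the multiplication by $|v|^2$.
The test operator
\begin{equation}
J_1=\int|z\rangle\langle z|\otimes\left(|z\rangle\langle z|\right)^T\frac{\mathrm{d}z}{\pi^m}
\end{equation}
sends $X$ to $\int\langle z|X|z\rangle\,|z\rangle\langle z|\,\mathrm{d}z/\pi^m$.
This map multiplies $\hat X$ by $e^{-|v|^2}$, so $J_1=e^{-C}$.
For $t>1$, let $J_t$ be the test operator obtained by displacing the prepared state by a centered complex Gaussian vector with variance $t-1$ per mode.
A displacement of the reference translates $v$.
Therefore, $J_t$ is the multiplication by the convolution of two Gaussian functions, and $J_t=t^{-m}e^{-C/t}$.
From \eqref{eq:test}, any coupling with source $\rho$ and target $\sigma$ satisfies
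\begin{equation}
S(\rho)-S(\sigma)\le\inf_{t\ge1}\left(m\ln t+\frac{c(\Pi)}{t}\right)=m\,\theta\!\left(\frac{c(\Pi)}{m}\right)\,,
\end{equation}
and \eqref{eq:gauss} follows by symmetry.

The thermal states with $N$ and $N+1$ photons per mode have squared distance $m\,(\sqrt{N+2}-\sqrt{N})^2$ \cite[Theorem 3]{dpt} and entropy difference $m\,(g(N+1)-g(N))$.
Both are asymptotic to $m/N$ for $N\to\infty$, so the constant is optimal.

For the last claim, we include the environment $F$ of the decoder in the target, whose entropy is then at most $\ln M$, and apply \eqref{eq:test} with the test operator $J_t^{\otimes n}\otimes\I_F$.
\end{proof}
\end{thm}

\section{Conclusions and perspectives}\label{sec:concl}
We have shown that the number of qubits saved by lossy compression is the largest entropy drop along a quantum transport plan with the given cost, and that this quantity and the quantum capacity determine each other.
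Of the three classical properties listed in the introduction, the strong converse survives, additivity fails, and a general single-letter formula would provide one for the quantum capacity of every channel.

Some questions remain open.
Our counterexamples employ costs built from channels, and we do not know whether additivity fails for the entanglement-fidelity cost.
In particular, we have not determined the exact rate of the isotropic qubit source.
By Theorem~\ref{thm:main}, closing the remaining gap amounts to finding a sharp bound on $S(\rho_n)-S(\sigma_n)$ in terms of the transport cost between states of $n$ qubits.
Finally, our proof of achievability uses that the source has a least positive eigenvalue, and for quantum Gaussian systems we have proved only the lower bound.

\appendix
\section{Sending the label of an ensemble}\label{sec:app}
The following lemma is a version of Winter's measurement compression theorem \cite{winter04} that keeps track of the post-measurement state.
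\begin{lem}\label{lem:label}
Let $\Omega=\sum_xp_x\,\tau_x$ be a finite convex decomposition of a state, let $\chi=S(\Omega)-\sum_xp_x\,S(\tau_x)$, and let $M_0=\lceil e^{N(\chi+\epsilon)}\rceil$ with $\epsilon>0$.
Let $\mathbf{x}_1,\ldots,\mathbf{x}_{M_0}$ be a codebook of independent strings of $N$ labels, each with distribution $p^{\otimes N}$.
For any codebook there is an instrument on $N$ copies of the system, with outcome $l\in\{1,\ldots,M_0\}$, such that the following holds.
If the instrument is applied to $\gamma_\Omega^{\otimes N}$, the trace distance between the joint state of $\mathbf{x}_l$, the systems and the references, averaged over the codebook, and
\begin{equation}\label{eq:ideal}
\Big(\sum_xp_x\,|x\rangle\langle x|\otimes\gamma_{\tau_x}\Big)^{\otimes N}
\end{equation}
tends to zero for $N\to\infty$.
\begin{proof}
For a string $\mathbf{x}$, let $\tau_{\mathbf{x}}=\tau_{x_1}\otimes\cdots\otimes\tau_{x_N}$.
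The quantum soft covering lemma \cite{ahlswede,cheng} states that, since $\epsilon>0$,
\begin{equation}
\eta=\Big\|\frac{1}{M_0}\sum_{l=1}^{M_0}\tau_{\mathbf{x}_l}-\Omega^{\otimes N}\Big\|_1
\end{equation}
tends to zero in expectation for $N\to\infty$.
The marginal on the references of
\begin{equation}\label{eq:coherent}
\frac{1}{\sqrt{M_0}}\sum_{l=1}^{M_0}|l\rangle\otimes\dket{\sqrt{\tau_{\mathbf{x}_l}}}
\end{equation}
is the transpose of $\frac{1}{M_0}\sum_l\tau_{\mathbf{x}_l}$.
From Uhlmann's theorem, an isometry that does not act on the references maps $\gamma_\Omega^{\otimes N}$ to a state within $2\sqrt{\eta}$ of \eqref{eq:coherent} in trace norm.
The instrument applies this isometry and measures $l$.
On the state \eqref{eq:coherent}, the outcome is uniform and leaves the state $\gamma_{\tau_{\mathbf{x}_l}}$.
The average over the codebook is then exactly \eqref{eq:ideal}, and the claim follows.
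\end{proof}
\end{lem}

\end{document}
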